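# When orbits reach a hole in an irrational polygon: a power law for escape

Claude

*Autonomous unpublished manuscript*

**Abstract.** The paper deals with finite time transport in polygonal billiards. Suppose that a polygon has an irrational angle and that each of its other angles is irrational or of the form $\pi/l$. We prove that for every hole the probability of surviving until time $T$ is $O(T^{-\gamma})$ for some $\gamma>0$. Such a bound also holds, uniformly, for a particle emitted in a random direction from any given point. No Diophantine or genericity condition is imposed, so the result covers almost every polygon and all irrational right triangles. Applications to polygonal scatterers and to the dimension of the trapped set are given.

## 1 Introduction

Ergodicity guarantees that almost every orbit visits a given open set, but it does not say how long one has to wait. A standard way to study the waiting time $\tau_H$ is to regard the set $H$ as a hole and to estimate the survival probability $\mu(\tau_H>T)$. For uniformly expanding maps this probability decays exponentially, and Bunimovich and Yurchenko [4] showed how the rate depends on the position of the hole. For intermittent maps it decays polynomially [5]. Bunimovich and Su [3] obtained a two-term expansion for a class of such maps, including multidimensional non-Markovian ones. These results rest on expansion. At the other extreme, the integrable circular billiard can be treated by explicit computation [2].

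Neither approach applies to a general polygon. If the angles are rational multiples of $\pi$, one can renormalize, which gives unique ergodicity in almost every direction [11] and even polynomial rates [1]. For irrational angles no renormalization is known. Dettmann's survey [6, Section 4] reports a numerical decay $C/T$ in an irrational polygon and poses the asymptotics of the survival probability in polygons as an open problem.

In this paper we prove **a power-law bound for the escape through an arbitrary hole, from an arbitrary source**. Let $Q$ be a polygon with at least one irrational angle, all of whose rational angles have the form $\pi/l$. Theorem 6.1 says that for every hole $H$ there are $C,\gamma>0$ such that
$$\sup_{o\in \operatorname{int}Q}\ \big|\{\theta:\tau_H(o,\theta)>T\}\big|\le CT^{-\gamma}.$$
It compares with earlier work as follows.

1. Ergodicity is known for a dense $G_\delta$ set of polygons [11], for polygons extremely well approximated by rational ones [14], and, by a recent preprint [12], for all irrational triangles. It gives $\mu(\tau_H>T)\to0$. To our knowledge, a power bound for all holes was not known in any irrational polygon.
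2. Ergodicity says nothing about a particular source, whose directions form a null set in the phase space. Our bound holds for every source, and hence for every initial distribution of positions.
3. The main new step is an inequality for the trajectories issuing from the corners (Sections 5.1–5.3). Following a beam until a corner splits it is a classical device [16, 9, 13]. Here it yields a measure-preserving injection, and then a hole-filling iteration of the kind used by Widman [15] for elliptic systems. To pass from the corners to the phase space we use an energy inequality that is not new. It is essentially the estimate in Section 4 of [12], based on Forni and Moll [8] and going back to Guillemin and Kazhdan [10].

We do not claim that our exponent is sharp, although Section 7 shows that $\gamma=1$ is false in general. Other rational angles are allowed only under a visibility condition on the hole.

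**Structure of the paper:** Section 2 defines the model, and Section 3 states the abstract theorem. Section 4 contains preliminaries and a scheme of the proof, which is carried out in Section 5. Section 6 applies the theorem to billiards and scatterers. Section 7 treats the trapped set and lower bounds. The Appendix proves the energy inequality.

The following notation is used.

1. $C,c$ are positive constants that depend only on the surface and the hole, unless a subscript says otherwise.
2. $|A|$ is the Lebesgue measure of a set $A$ of directions, and $\|\cdot\|_2$ is the $L^2$ norm.
3. $\mathbb R^2$ is identified with $\mathbb C$, and $a_+=\max(a,0)$.

All sets that occur are Borel or analytic, hence measurable.

## 2 An abstract model

A billiard trajectory unfolds to a geodesic on a flat surface, so we work with such surfaces.

**Definition 2.1 (Open flat surfaces).**

1. **Surface:** $S$ is a closed connected oriented surface with a Euclidean metric having a finite set $\Sigma$ of cone points, of angles $\alpha_p$. A cone point is *rational* or *irrational* according to whether $\alpha_p/\pi$ is.
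2. **Dynamics:** $M$ is the unit tangent bundle of $S\setminus\Sigma$, with fibres $M_o$, and $\Phi^t$ is the geodesic flow. An orbit stops when it reaches $\Sigma$. In flat coordinates, $M$ carries the metric $dx^2+dy^2+d\theta^2$ and the invariant measure $\mu=dx\,dy\,d\theta$.
3. **Hole:** $H\subset M$ is a nonempty open set.
4. **Rays:** a *ray* is a triple $\omega=(p,\phi,\sigma)$ with $p\in\Sigma$, $\phi\in\mathbb R/\alpha_p\mathbb Z$ and $\sigma=\pm1$. It stands for the geodesic leaving $p$ in the direction $\phi$, equipped with $\sigma$ times its unit tangent vectors. It is *outgoing* if $\sigma=1$ and *incoming* otherwise. It *enters* a subset of $M$ if one of its vectors lies there. The rays at $p$ form a pair of circles $\Omega_p$. The *half-turn* is
$$R(p,\phi,\sigma)=(p,\phi+\pi,-\sigma).$$
Thus $\omega$ and $R\omega$ are the two halves of an orbit grazing $p$.
5. **Irrationality:** at least one cone point is irrational.
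6. **Rational cone points:** if $p$ is rational, every $R$-orbit in $\Omega_p$ contains a ray that enters $H$.

**Escape rates:** put $\tau_H(z)=\inf\{t\ge0:\Phi^tz\in H\}$, with $\inf\emptyset=\infty$. The decay of its tail will be expressed through one integer, which we now define.

Call $p$ *lit* if some ray at $p$ enters $H$, and *dark* otherwise. Let $\Omega$ be the union of the $\Omega_p$ over the lit points. The rays entering $H$ form an open set. This set meets every $R$-orbit in $\Omega$: at rational points by item 6, and at irrational points because $R^2$ is an irrational rotation. By compactness, there is $n\ge1$ such that
$$\text{for every }\omega\in\Omega,\text{ one of }R^{-1}\omega,\dots,R^{-n}\omega\text{ enters }H.\tag{2.1}$$

**Remark 2.2.** If all cone points are irrational, every nonempty open set is an admissible hole. We do not assume that any cone point is lit. Lemma 5.6 will show that all of them are.

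## 3 Main theorem

**Theorem 3.1 (Power law for escape).** *Let $(S,H)$ be as in Definition 2.1, let $n$ satisfy (2.1), and put*
$$\kappa=\frac1{4n\log(192n)}.$$
*Then for all $T\ge1$:*

1. $\mu(\tau_H>T)\le CT^{-\kappa/4}$;
2. $|\{z\in M_o:\tau_H(z)>T\}|\le CT^{-\kappa^2/8}$ *for every $o\in S\setminus\Sigma$, with $C$ independent of $o$.*

**Remark 3.2.** The arithmetic of the angles affects the exponents only through $n$, the time that a few circle rotations need to meet a fixed open set. This is why Liouville angles cause no difficulty.

## 4 Preliminary results

### 4.1 Normalizations

By the compactness argument that gave (2.1), there is an open set $H'\Subset H$ with the same lit points for which (2.1) holds with the same $n$. We may therefore assume that $H$ is relatively compact in $M$. After rescaling $S$ we may also assume:

- **(N1)** Every geodesic segment joining cone points has length at least $2$, and the base points of $H$ are at distance at least $2$ from $\Sigma$.
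- **(N2)** Every subset of $S$ of diameter at most $2$ lies in a Euclidean disc or in a standard conical neighbourhood of one cone point.

For $0<\epsilon\le1/10$ define the compact set $H_\epsilon=\{z\in H:\operatorname{dist}(z,M\setminus H)\ge10\epsilon\}$. Then
$$\operatorname{dist}(z,H_\epsilon)\le5\epsilon\ \Rightarrow\ z\in H_{\epsilon/2},\qquad \operatorname{dist}(z,H_{\epsilon/2})\le\epsilon\ \Rightarrow\ z\in H_{\epsilon/3}.\tag{4.1}$$

### 4.2 Charts

Let $z\in M$ and $v=re^{i\psi}$. Follow the geodesic making the angle $\psi$ with $z$ for a distance $r$, and let $z[v]$ be the parallel transport of $z$ along it. In particular $z[t,0]=\Phi^tz$.

Similarly, let $\omega=(p,\phi,\sigma)$ be a ray and $v=re^{i\psi}$ with $r>0$ and $|\psi|<\pi$. Follow the geodesic leaving $p$ in the direction $\phi+\psi$ for a distance $r$. Let $\omega[v]$ be $\sigma$ times its unit tangent, rotated by $-\psi$. Then $\omega[t,0]$ runs along the ray.

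Let $\xi$ be a vector or a ray. We say that $\xi$ *sees a cone point at* $v\ne0$ if the above geodesic segment ends in $\Sigma$ and has no interior point in $\Sigma$. A convex set $K\ni0$ is *free* for $\xi$ if $\xi$ sees no cone point in $K$. The following standard facts are obtained by unfolding.

- **(C1)** Only finitely many geodesic segments of bounded length join a given point to $\Sigma$. Hence only countably many rays, and countably many orbits through a given fibre, reach $\Sigma$.
- **(C2)** On a free set $K$ (minus the origin, if $\xi$ is a ray), the base point of $\xi[v]$ depends locally isometrically on $v$, and the vectors $\xi[v]$ are parallel. Segments correspond to geodesics, and horizontal segments to orbits. The chart of a vector $\xi[v]$, or of a horizontal ray at a cone point on $\partial K$, differs on $K$ from that of $\xi$ by a translation, possibly composed with $v\mapsto-v$.
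- **(C3)** $\omega[x,y]=(R^{\pm1}\omega)[-x,-y]$ for $\pm y>0$.
- **(C4)** As $\xi$ ranges over $\Omega_p$ or $M_o$, the map $(\xi,v)\mapsto\xi[v]$ has the local form $(\phi,v)\mapsto(v_0+e^{i\phi}v,\ \phi+\phi_0)$. It is therefore a local diffeomorphism with Jacobian $1$.

### 4.3 Clear and obstructed rays

Let $t_\epsilon(\omega)$ be the first $t$ with $\omega[t,0]\in H_\epsilon$, or $\infty$ if there is none. Define
$$G^\pm(\epsilon)=\big\{\omega\in\Omega:\ t_\epsilon(\omega)<\infty\text{ and }[0,t_\epsilon(\omega)]\times(\pm[0,\epsilon])\text{ is free for }\omega\big\}.$$
These are the rays that reach the hole with a clear strip of width $\epsilon$ on their left, respectively right. Put
$$E^\pm(\epsilon)=\Omega\setminus G^\pm(\epsilon),\qquad E(\epsilon)=E^+(\epsilon)\cup E^-(\epsilon),\qquad s(\epsilon)=|E(\epsilon)|.$$
We call the rays of $E(\epsilon)$ *obstructed*. The sets $E^\pm(\epsilon)$ shrink as $\epsilon$ decreases.

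**Lemma 4.1.** *For all small $\epsilon$, $\ s(\epsilon)\le n\,|E(\epsilon)\setminus RE(\epsilon)|$.*

*Proof.* A ray that enters $H$ is an interior point of $G^+(\epsilon)\cap G^-(\epsilon)$ once $\epsilon$ is small. By (2.1) and compactness, for all small $\epsilon$ and every $\omega\in\Omega$, one of $R^{-1}\omega,\dots,R^{-n}\omega$ lies outside $E=E(\epsilon)$. Hence $E\subset\bigcup_{j=0}^{n-1}R^j(E\setminus RE)$. ∎

### 4.4 Scheme of the proof

1. Rotating a ray slightly, we show that a ray which is clear on one side is rarely very close to a cone point on the other side.
2. Following a beam from the hole past a cone point, we show that $E(\epsilon)$ is almost $R$-invariant unless $s$ drops substantially below the scale $\epsilon$.
3. Lemma 4.1 forbids almost invariance. So $s$ drops by a fixed factor at every scale, which gives a power law for rays.
4. A long orbit segment that avoids the hole either has a wide free strip around it or runs next to one of the few exceptional rays. The energy inequality turns this into a bound at every source.

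## 5 Proof of Theorem 3.1

### 5.1 Rotating a ray

**Lemma 5.1.** *For $0<\eta\le1/8$, $\ |G^\pm(\epsilon)\cap E^\mp(\eta\epsilon)|\le8\eta\, s(\epsilon)$.*

*Proof.* By symmetry it suffices to consider $\omega=(p,\phi,\sigma)\in G^+(\epsilon)\cap E^-(\eta\epsilon)$. Put $t=t_{\epsilon/2}(\omega)$, so that $t_{\eta\epsilon}(\omega)\le t<\infty$. Then $\omega$ sees a cone point at some $\ell e^{-i\psi_0}\in[0,t]\times[-\eta\epsilon,0)$. By (N1), $\ell\ge2$. Also
$$\psi_0\le2\eta\epsilon/\ell,\qquad t\ge\ell-\eta\epsilon.$$

We claim that $\omega_\psi=(p,\phi-\psi,\sigma)$ lies in $E^+(\epsilon)$ for all $\psi\in[\psi_0,\epsilon/(2\ell)]$. Suppose instead that $\omega_\psi\in G^+(\epsilon)$, and let $t'=t_\epsilon(\omega_\psi)$. This ray sees the same cone point at $\ell e^{i(\psi-\psi_0)}$, at a height in $[0,\epsilon/2]$. Therefore $t'<\ell$.

The point $(t'-\epsilon)e^{i\psi}$ lies in the free rectangle of $\omega_\psi$, within $3\epsilon/2$ of $(t',0)$. The vector $\omega[t'-\epsilon,0]$ is obtained from $\omega_\psi[(t'-\epsilon)e^{i\psi}]$ by a rotation through $\psi\le\epsilon$. By (4.1) it belongs to $H_{\epsilon/2}$. Since $t'-\epsilon<\ell-\epsilon<t$, this contradicts the definition of $t$ and proves the claim.

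The arc of rays in the claim has length at least $\epsilon/(4\ell)$. Let $I$ be the connected component of $E^+(\epsilon)$ containing it. Since $\omega\notin I$, the ray $\omega$ lies beyond the upper endpoint of $I$, at a distance at most $\psi_0\le8\eta|I|$. Summing over the components of positive length proves the lemma. ∎

Now consider the obstructed rays that become clear on at least one side at the scale $\epsilon/3$:
$$N(\epsilon)=E(\epsilon)\cap\big(G^+(\epsilon/3)\cup G^-(\epsilon/3)\big).$$
A ray in $G^\pm(\epsilon/3)\cap E(\eta\epsilon/3)$ belongs to $E^\mp(\eta\epsilon/3)$. So Lemma 5.1, applied at the scale $\epsilon/3$, gives
$$|N(\epsilon)|\le s(\epsilon)-s(\eta\epsilon/3)+16\eta\,s(\epsilon).\tag{5.1}$$

### 5.2 Passing a cone point

**Lemma 5.2.** *Let $A=\{\omega\in G^+(\epsilon):R\omega\in E^-(\epsilon/3)\}$. Then $|A|\le|N(\epsilon)|$.*

*Proof.* We construct a measure-preserving injection from almost all of $A$ into $N(\epsilon)$. Discard the countably many $\omega$ for which $R\omega$ reaches $\Sigma$. For $\omega\in A$ put $t=t_\epsilon(\omega)$ and work in the upper half-plane of the chart of $\omega$. By (C3), $R\omega$ runs along the negative $x$-axis. We observe that
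$$\text{if }(-a,0]\times[0,\epsilon]\text{ is free, then none of its points is mapped into }H_{\epsilon/2}.\tag{5.2}$$
Otherwise, by (4.1), $R\omega$ would enter $H_{\epsilon/3}$ before time $a$, and so it would belong to $G^-(\epsilon/3)$.

*Step 1: the map.* Suppose that the whole strip $(-\infty,t]\times[0,\epsilon]$ is free. For $v\in[t-\epsilon,t]\times(0,\epsilon]$ we have $\omega[v]\in H_{\epsilon/2}$. By (5.2), the orbit of $\omega[v]$ leaves $H_{\epsilon/2}$ forever in one time direction. By Poincaré recurrence and (C4), this happens only for a null set of $\omega$, which we discard.

For the remaining $\omega$, let $q$ be the cone point seen at $(-a,b)$, with $0<b\le\epsilon$ and $a>0$ minimal. The rectangle $(-a,t]\times[0,\epsilon]$ is free. Let $\omega'$ be the ray from $q$ that runs to the right along $y=b$ and has the same sign as $\omega$. By (C2), $\omega'[x,y]=\omega[x-a,y+b]$ on the rectangle
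$$\Pi=(0,a+t]\times[-b,\epsilon-b].$$
In $\Pi$, the ray $\omega'$ sees exactly one cone point, namely the initial point of $\omega$, at $(a,-b)$.

*Step 2: $\omega'\in N(\epsilon)$.* By (4.1),
$$\omega'[a+t,0]=\omega[t,b]\in H_{\epsilon/2}.\tag{5.3}$$
In particular $q$ is lit. If $b\le\epsilon/2$, then $\omega'\in G^+(\epsilon/3)$. If $b>\epsilon/2$, then $\omega'\in G^-(\epsilon/3)$. On the other hand, (5.2) gives $t_\epsilon(\omega')>a$, and $\omega'$ sees a cone point at $(a,-b)$. Hence $\omega'\in E^-(\epsilon)$.

*Step 3: injectivity.* Let $\omega_1\ne\omega_2$ have the same image $\omega'$, with data $a_i,b_i,t_i,\Pi_i$ and $a_1\le a_2$. The point $(a_i,-b_i)$ determines $\omega_i$, so the two points are distinct. Since $(a_1,-b_1)\notin\Pi_2$, we have $b_1>b_2$. Since $(a_2,-b_2)\notin\Pi_1$, we then have $a_2>a_1+t_1$. Now (5.3) for $\omega_1$ contradicts (5.2) for $\omega_2$.

*Step 4: measure.* There are countably many geodesic segments joining cone points. When the segment from $q$ to the initial point of $\omega$ is fixed, turning $\omega$ turns $\omega'$ by the same angle. So the injection $\omega\mapsto\omega'$ is an isometry on each of countably many pieces. ∎

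### 5.3 A power law for rays

**Proposition 5.3.** $s(\epsilon)\le C\epsilon^\kappa$.

*Proof.* Let $\omega\notin E(\epsilon)$ and $R\omega\in E(\epsilon)$. If $R\omega\in G^-(\epsilon/3)$, then $R\omega\in N(\epsilon)$. Otherwise $\omega\in A$. By Lemma 5.2, $|E(\epsilon)\setminus RE(\epsilon)|\le2|N(\epsilon)|$. Together with Lemma 4.1 and (5.1), this gives, for small $\epsilon$,
$$\frac{s(\epsilon)}{2n}\le s(\epsilon)-s(\eta\epsilon/3)+16\eta\,s(\epsilon).$$
Choosing $\eta=1/(64n)$, we obtain
$$s\Big(\frac{\epsilon}{192n}\Big)\le\Big(1-\frac1{4n}\Big)s(\epsilon)\le(192n)^{-\kappa}s(\epsilon).$$
Iteration and the monotonicity of $s$ finish the proof. ∎

From now on $T$ is large, and $\epsilon,\delta$ are defined by
$$T=\epsilon^{-1-\kappa},\qquad\delta=\epsilon^\kappa=\frac1{\epsilon T}.$$
Since $\kappa<1/20$, we have $\delta\le T^{-0.9\kappa}$.

Call $\omega$ *good* if $\omega\in G^+(\epsilon)\cap G^-(\epsilon)$ and $t_\epsilon(\omega)\le T$. Let $\mathcal B$ be the set of $\omega\in\Omega$ such that at least one of $R^{-1}\omega,\omega,R\omega$ is not good.

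**Lemma 5.4.** $|\mathcal B|\le C\delta$.

*Proof.* By Proposition 5.3, it suffices to estimate the measure of the rays of a fixed sign for which $[0,T]\times[-\epsilon,\epsilon]$ is free. For these rays and $v\in(0,T)\times(-\epsilon/2,\epsilon/2)$, the map $(\omega,v)\mapsto\omega[v]$ is injective.

Indeed, suppose that $\omega_1[v_1]=\omega_2[v_2]$, where $v_1$ has the larger abscissa. In the chart of $\omega_1$, the segment from $v_1$ to $v_1-v_2$ stays in the free rectangle and ends at the initial point of $\omega_2$. This forces $v_1=v_2$ and $\omega_1=\omega_2$.

By (C4), these rays have measure at most $\mu(M)/(\epsilon T)$. ∎

### 5.4 From rays to the phase space

Put $\|(x,y)\|=\max(|x|/T,\ 2|y|/\epsilon)$. For $z\in M$, let $d(z)$ be the largest $\rho\le1$ such that $\{\|v\|<\rho\}$ is free for $z$, and let $K_z=\{\|v\|<d(z)\}$. By (C2),
$$|d(z[v])-d(z)|\le\|v\|\quad\text{for }v\in K_z.\tag{5.4}$$

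A cone point $p$ *touches* $z$ if $z$ sees it on $\partial K_z$. Some cone point touches $z$ whenever $d(z)<1$. If $p$ touches $z$, there is a ray $\omega\in\Omega_p$ such that
$$z=\omega[v],\qquad v=(x,y),\qquad x\ge0,\qquad\|v\|=d(z).\tag{5.5}$$
The ray is outgoing if $p$ is behind $z$ and incoming if $p$ is ahead. The box $v+K_z$ lies in one of the half-planes $x>0$, $y>0$, $y<0$, and the chart of $\omega$ is defined on it.

Call $z$ *exposed* if $d(z)=1$, or if $d(z)\ge T^{-2}$ and (5.5) holds with some $\omega\in\mathcal B$.

**Lemma 5.5.** *Let $F\subset M$ be a Borel set such that:*

*(a) if $z\in F$, then $z[K_z]\cap H_{\epsilon/2}=\emptyset$;*

*(b) if $z\notin F$, $v\in K_z$ and $z[v]\in F$, then $z[\lambda v]$ is exposed for some $\lambda\in[0,1]$.*

*Then $|F\cap M_o|\le CT^{-\kappa/4}$ for every $o\in S\setminus\Sigma$.*

*Proof.* Define
$$\Delta(z)=\inf\{\|v\|:v\in K_z,\ z[v]\in F\},\qquad u=(1-10\Delta/d)_+.$$
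Then $u=1$ on $F$. If $u(z)>0$, then (5.4) shows that $z\in z'[K_{z'}]$ for some $z'\in F$. By (a), $u$ therefore vanishes on $H_{\epsilon/2}$, which contains an open set independent of $T$.

By (C2) and (5.4), $|u(z[v])-u(z)|\le C\|v\|/d(z)$ for $\|v\|\le d(z)/10$. So in flat coordinates $u$ is locally Lipschitz in position for each direction. Let $X$ and $Y$ denote differentiation along $z[x,0]$ and $z[0,y]$, and let $Z=\{0<u<1\}$. Almost everywhere,
$$|Xu|\le\frac{C}{Td}\mathbf 1_Z,\qquad|Yu|\le\frac{C}{\epsilon d}\mathbf 1_Z.\tag{5.6}$$

If $z\in Z$, then by (b) there is an exposed vector $z[v]$ with $\|v\|\le d(z)/10$. Hence $d(z)\ge T^{-2}/2$. If moreover $d(z)<1/2$, then $d(z[v])<1$, and so $z=\omega[v']$ with $\omega\in\mathcal B$ and $\|v'\|\le2d(z)$. By (C4) and Lemma 5.4, for $\rho<1/2$,
$$\mu(Z\cap\{d\le\rho\})\le8\rho^2\epsilon T|\mathcal B|\le C\rho^2.$$
Summing over dyadic $\rho$ gives $\int_Zd^{-2}\,d\mu\le C\log T$. Now (5.6) yields
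$$\|Xu\|_2\|Yu\|_2\le C\delta\log T,\qquad|Xu|+|Yu|\le CT^3.$$
By Proposition 8.1, for every $m\ge2$,
$$|F\cap M_o|^{1+2/m}\le C_mT^{6/m}(\delta\log T)^{1/2}.$$
Since $\delta^{1/2}\le T^{-0.45\kappa}$, a sufficiently large fixed $m$ gives the claim. ∎

**Lemma 5.6.** *Every cone point is lit.*

*Proof.* Let $F$ be the set of vectors touched by a dark point. We check the hypotheses of Lemma 5.5.

(a) Write $z\in F$ as in (5.5), with $\omega$ at a dark point. Suppose that $\omega[v']\in H_{\epsilon/2}$ for some $v'\in v+K_z$. By (N1), $|v'|\ge2$, while the height of $v'$ is at most $\epsilon$ in absolute value. So the segment $[0,v']$ makes an angle at most $\epsilon$ with the horizontal. By (4.1), one of the two rays along this segment enters $H$, which is impossible at a dark point.

(b) Consider the three sets of $\lambda\in[0,1]$ for which $z[\lambda v]$ is touched by a dark point, is touched by a lit point, or has $d=1$. They are closed and cover $[0,1]$. The first contains $1$ but not $0$, so it meets one of the other two. It remains to show that a vector $z'$ touched by both a lit point $p$ and a dark point $q$ is exposed.

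Write $z'=\omega[v']$ as in (5.5), with $\omega\in\Omega_p$. In this chart $q$ lies at a point $(a,b)$ on the boundary of $v'+K_{z'}$. Here $|b|\le\epsilon$, and so $|a|\ge1$ by (N1). In particular $d(z')\ge1/(2T)\ge T^{-2}$.

Suppose that $\omega\notin\mathcal B$. If $a<0$, use (C3) to replace $\omega$ by $R^{\pm1}\omega$. We may thus assume that $a>0$ and that $\omega$ is good. The ray $\omega$ sees a cone point on the segment from $0$ to $(a,b)$, so $t_\epsilon(\omega)<a$. The box then contains a point $(t_\epsilon(\omega),y)$ with $|y|\le\epsilon$. This point is mapped into $H_{\epsilon/2}$, contradicting (a). Hence $\omega\in\mathcal B$, and $z'$ is exposed.

Now suppose that a dark point $q$ exists, and take $o$ with $0<\operatorname{dist}(o,q)<\epsilon/(4T)$. Every $z\in M_o$ has $d(z)<1/(2T)$, so by (N1) only $q$ can touch it. Thus $M_o\subset F$, which contradicts Lemma 5.5 for large $T$. ∎

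**Proposition 5.7.** *For every $o\in S\setminus\Sigma$,*
$$|\{z\in M_o:\Phi^tz\notin H\text{ for all }|t|\le T\}|\le CT^{-\kappa/4}.$$
*If $\operatorname{dist}(o,\Sigma)\le\epsilon$, then even $|\{z\in M_o:\tau_H(z)>T\}|\le C\delta$.*

*Proof.* First let $\operatorname{dist}(o,p)\le\epsilon$ with $p\in\Sigma$. All but one $z\in M_o$ have the form $\omega[v]$, with $\omega\in\Omega_p$ outgoing and $|v|\le\epsilon$. The map $z\mapsto\omega$ is a local isometry of bounded multiplicity. If $\omega$ is good, the orbit of $z$ passes $p$, runs in the free rectangle of $\omega$, and is in $H$ at the abscissa $t_\epsilon(\omega)-\epsilon$. So $\tau_H(z)\le T$. Lemmas 5.4 and 5.6 give the second assertion, and hence also the first for such $o$.

Now let $\operatorname{dist}(o,\Sigma)>\epsilon$, so that $d\ge\epsilon/(2T)\ge T^{-2}$ on $M_o$. Let $F$ be the set of $z$ with $d(z)\ge T^{-2}$ whose orbit is defined and avoids $H$ for $|t|\le T$. It suffices to check the hypotheses of Lemma 5.5.

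Hypothesis (a) holds because $z[x,y]\in H_{\epsilon/2}$ with $(x,y)\in K_z$ implies $z[x,0]\in H$.

For (b) we show that every $z\in F$ is exposed. If $d(z)<1$, write $z=\omega[x,y]$ as in (5.5). By Lemma 5.6, $\omega\in\Omega$. Suppose that $\omega$ is good, and put $t=t_\epsilon(\omega)$. The horizontal segment from $(x,y)$ to $(t,y)$ lies in the free rectangle of $\omega$ if $x\le t$, and in the box $(x,y)+K_z$ if $x>t$. So the orbit of $z$ reaches $\omega[t,y]\in H$, forwards or backwards, in time $|t-x|\le T$. This is impossible for $z\in F$. Hence $\omega\in\mathcal B$. ∎

### 5.5 The final step of the proof

*Proof of Theorem 3.1.* Part 1 follows by integrating Proposition 5.7 over $o$ and using the invariance of $\mu$.

For part 2 we must also control the orbits that met the hole in the past. By Proposition 5.7 we may assume that $\operatorname{dist}(o,\Sigma)>\epsilon$. Fix $H'\Subset H$ as in Section 4.1, and put $L=T^{\kappa/2}$. Let $\Theta$ be the set of $z\in M_o$ whose orbit never reaches $\Sigma$, for which $\tau_H(z)>2T$, and for which $\Phi^{-t}z\in H'$ for some $t\in[0,L]$. Proposition 5.7, applied to $H'$ and the time $L$, gives
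$$|\{z\in M_o:\tau_H(z)>2T\}|\le CL^{-\kappa/4}+|\Theta|.\tag{5.7}$$

*Claim.* Let $z\in\Theta$ and $a\le T$, and let $[0,a)\times[-\epsilon,\epsilon]$ be free for $z$. Then at most $CL$ points $v$ of this rectangle satisfy $z[v]\in\Theta$.

Indeed, if $v=(x,y)$ is such a point and $x\ge L$, then $z[x-t,y]\in H'$ for some $t\in[0,L]$. For small $\epsilon$ this gives $z[x-t,0]\in H$, contradicting $\tau_H(z)>2T$. So $x<L$. By (N2), a piece of the rectangle of length $1$ is mapped into a Euclidean disc, or into a cone of angle $\alpha_p$ where it subtends an angle at most $\pi$. It therefore covers $o$ at most $1+\pi/\min_p\alpha_p$ times. This proves the claim.

For $z\in\Theta$, let $a(z)\in(0,T]$ be the largest $a$ allowed in the claim. Split $\Theta$ into $\Theta_1=\{a=T\}$ and $\Theta_2=\{a<T\}$.

*Estimate of $\Theta_1$.* Consider $(z,v)\mapsto z[v]$ for $z\in\Theta_1$ and $v\in(0,T)\times(-\epsilon/2,\epsilon/2)$. If $z_1[v_1]=z_2[v_2]$ and $v_1$ has the larger abscissa, then $z_2=z_1[v_1-v_2]$. By the claim, the map is at most $CL$-to-one. Hence (C4) gives $|\Theta_1|\le CL/(\epsilon T)=CL\delta$.

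*Estimate of $\Theta_2$.* A vector $z\in\Theta_2$ sees a cone point at $(a,b)$, with $a=a(z)$ and $0<|b|\le\epsilon$. Thus $z=\omega[a,b]$ for an incoming ray $\omega$. By (C3), after time $a$ the orbit runs parallel to $R^{\pm1}\omega$, at distance $|b|$. If that ray were good, we would have $\tau_H(z)\le2T$. Hence $\omega\in\mathcal B$.

The map $z\mapsto\omega$ is a piecewise isometry. Suppose that $z_1,z_2$ have the same image, with $a_2\le a_1$ and $b_1b_2>0$. Then $z_2=z_1[a_1-a_2,\ b_1-b_2]$, and this point lies in the free rectangle of $z_1$. By the claim, the multiplicity is at most $CL$. Hence $|\Theta_2|\le CL|\mathcal B|\le CL\delta$.

The right side of (5.7) is therefore at most $CT^{-\kappa^2/8}+CT^{-0.4\kappa}\le CT^{-\kappa^2/8}$. ∎

## 6 Applications to explicit models

### 6.1 Polygonal billiards

#### 6.1.1 Examples

Let $Q$ be a bounded connected polygon, not necessarily convex or simply connected. A *hole* is a nonempty open subset of $\operatorname{int}Q\times S^1$, or an open interval in a side of $Q$. We assume:

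- **(P1)** At least one angle is an irrational multiple of $\pi$.
- **(P2)** At each vertex of angle $\pi k/l$, with $k\ge2$ and $\gcd(k,l)=1$, the directions whose trajectories reach the hole contain an arc longer than $2\pi/l$.

Condition (P2) is vacuous when every angle is irrational or of the form $\pi/l$, and then **every** hole is allowed. This class contains all polygons whose angles are all irrational, and so almost every polygon. It also contains all irrational right triangles, isosceles triangles and parallelograms.

If $Q$ is convex of diameter $D$ and the hole is a disc of radius $r$ in $Q$, with all directions, then (P2) holds as soon as $l>\pi D/r$. For a given ratio $r/D$ it thus excludes only finitely many values of the angles.

#### 6.1.2 Verifying the conditions of Definition 2.1

If the hole is a boundary interval, replace it by the open set of states that reach it in time less than $1$. This changes $\tau_H$ by at most $1$.

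Glue two copies of $Q$ along their sides to get a flat surface $S_0$, whose cone angles are twice the angles of $Q$. Let $p_0$ be an irrational cone point, and let $p_1,\dots,p_j$ be the cone points with angles of the form $2\pi/l_i$. The loops around $p_1,\dots,p_j$ are part of a basis of $H_1(S_0\setminus\{p_0,\dots,p_j\};\mathbb Z)$. So there is a homomorphism onto $\prod_i\mathbb Z/l_i$ sending them to the standard generators.

Let $S\to S_0$ be the associated finite branched cover. The points over $p_1,\dots,p_j$ have angle $2\pi$, and we regard them as regular. The points over irrational cone points are irrational, which gives item 5.

Each remaining cone point has angle $2\pi k/l$, with $k,l$ as in (P2). There the $R^2$-orbits of outgoing rays have spacing $2\pi/l$, so (P2) gives item 6 for the preimage of the hole.

Finally, the projection $S\to Q$ maps geodesics to billiard trajectories and preserves angular measure.

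#### 6.1.3 Conclusions

Theorem 3.1 now gives the following result.

**Theorem 6.1.** *Let $Q$ and $H$ satisfy (P1) and (P2). There are $C,\gamma>0$ such that*
$$|\{\theta:\tau_H(o,\theta)>T\}|\le CT^{-\gamma}$$
*for every $o\in\operatorname{int}Q$ and every $T\ge1$. In particular, the survival probability with respect to Liouville measure is $O(T^{-\gamma})$.*

### 6.2 Polygonal scatterers

**Theorem 6.2.** *Let a disc $B\subset\mathbb R^2$ contain finitely many disjoint reflecting obstacles, each a simple polygon with all angles irrational. There are $C,\gamma>0$ such that, for every light source in $B$ outside the obstacles, the fraction of light still in $B$ at time $T\ge1$ is at most $CT^{-\gamma}$.*

*Proof.* Enclose $\overline B$ in a larger square, and let $Q$ be the square minus the obstacles. Its angles are irrational or equal to $\pi/2$. Apply Theorem 6.1 to the hole $(\operatorname{int}Q\setminus\overline B)\times S^1$. In the plane, light that leaves $\overline B$ does not return. ∎

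## 7 Which orbits never escape, and how slow the escape can be

**Corollary 7.1 (The trapped set).** *In the setting of Theorem 3.1, the $r$-neighbourhood of $\{\tau_H=\infty\}$ has measure at most $Cr^{\kappa/12}$. In particular, this set has Hausdorff dimension at most $3-\kappa/12$.*

*Proof.* Take $H'\Subset H$ as in Section 4.1, let $T$ be large, and put $\rho=T^{-2}$. Let $W$ be the set of $z$ with $\tau_{H'}(z)\le T$ for which $[-\rho,T+\rho]\times[-\rho,\rho]$ is free.

If this rectangle is not free, then $z=\omega[v]$ for a ray $\omega$ and some $v\in[0,T+\rho]\times[-\rho,\rho]$. So Theorem 3.1 and (C4) give $\mu(M\setminus W)\le CT^{-\kappa/4}$.

The orbit of any vector within $\rho/(4T)$ of some $z\in W$ stays in the free rectangle of $z$ up to time $T$, and so enters $H$. Hence the $T^{-3}/4$-neighbourhood of $\{\tau_H=\infty\}$ is disjoint from $W$. ∎

The decay is in general no faster than polynomial, and it can be slower than $C/T$.

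**Proposition 7.2 (Lower bounds).**

1. *If a periodic trajectory stays at a positive distance from the hole, then $\mu(\tau_H>T)\ge c/T$ for $T\ge1$.*
2. *There is a polygon with a hole, satisfying (P1) and (P2), for which $\mu(\tau_H>T)\ge cT^{-1}\log T$ for $T\ge2$.*

*Proof.* Part 1 is the usual estimate. The trajectory is the core of a flat cylinder of some small width $2w$. States within $w/2$ of the core, making an angle at most $w/(2T)$ with it, stay in the cylinder for time $T$ and avoid the hole.

For part 2, attach to the square $[0,1]^2$, from below, an isosceles triangle with base $J=[1/3,2/3]\times\{0\}$ and base angles of one radian. The resulting polygon has angles $\pi/2$, $\pi+1$ and $\pi-2$. Put the hole in the triangle. A trajectory of the square survives as long as it avoids $J$.

Unfold the square to $\mathbb R^2/(2\mathbb Z)^2$, and consider the directions with
$$\cot\theta=j+\xi,\qquad j\in\{1,\dots,\lfloor T\rfloor\},\qquad0\le\xi\le\frac{j}{12T}.$$
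Successive crossings of the line $y=0$ are at least $2j$ apart in time, and the crossing point advances by $2\xi$ modulo $2$. During time $T$ it moves by at most $1/12$. So $J$ is avoided if the first crossing is within $1/6$ of the origin, which is the case for one sixth of all positions. For each $j$ the directions have measure at least $c/(jT)$. Summing over $j$ gives the claim. ∎

**Remark 7.3.** Under (P1) and (P2), if some periodic trajectory stays away from the hole, then
$$cT^{-1}\le\mu(\tau_H>T)\le CT^{-\gamma}.$$
Periodic trajectories are classical in acute and right triangles, and a recent preprint of Forni [7] asserts their existence in every polygon. We do not know the optimal exponent, nor whether (P2) can be removed.

## 8 Appendix

Recall that in flat coordinates $X=\cos\theta\,\partial_x+\sin\theta\,\partial_y$ and $Y=-\sin\theta\,\partial_x+\cos\theta\,\partial_y$. Step 1 below is the argument of [8, 12], included for completeness.

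**Proposition 8.1.** *Suppose that $S$ has an irrational cone point, and let $U\subset M$ be nonempty and open. Let $u:M\to[0,1]$ be measurable, vanish on $U$, and be locally Lipschitz in position for each direction. Assume that $|Xu|+|Yu|\le\Lambda$, where $\Lambda\ge1$. Then for every $m\ge2$ the fibre average $u_0$ satisfies*
$$\big(\sup u_0\big)^{1+2/m}\le C_{m,U}\,\Lambda^{2/m}\big(\|Xu\|_2\|Yu\|_2\big)^{1/2}.$$

*Proof.* Put $\mathcal E=\|Xu\|_2\|Yu\|_2$.

*Step 1: gradients.* Locally write $u=\sum_ju_je^{ij\theta}$. A change of flat chart multiplies $u_j$ by a constant of modulus one. With $\partial=(\partial_x-i\partial_y)/2$,
$$(Xu)_j=\partial u_{j-1}+\bar\partial u_{j+1},\qquad(Yu)_j=i(\partial u_{j-1}-\bar\partial u_{j+1}).$$
The form $(|\partial u_j|^2-|\bar\partial u_j|^2)\,dx\wedge dy$ is a constant multiple of $d(u_j\,d\bar u_j)$. The form $u_j\,d\bar u_j$ is bounded and globally defined on $S\setminus\Sigma$. Cutting off at distance $r$ from $\Sigma$ produces an error $O(r)$ in Stokes' formula. Therefore
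$$D_j:=\|\partial u_j\|_2^2=\|\bar\partial u_j\|_2^2=\tfrac14\|\nabla u_j\|_2^2.$$
It follows that
$$D_{j-1}-D_{j+1}=\operatorname{Re}\langle(Xu)_j,-i(Yu)_j\rangle.$$
Also $D_j\to0$ as $j\to\infty$, by Parseval's identity. Telescoping and the Cauchy–Schwarz inequality give $\|\nabla u_j\|_2^2\le C\mathcal E$ for all $j$.

*Step 2: the hole.* Choose a disc $B$ and an arc $I$ with $B\times I\subset U$. Let $S'\subset S\setminus\Sigma$ be a compact connected smooth subsurface containing $B$ and a loop around an irrational cone point $p$. For $j\ne0$, the coefficient $u_j$ is a section of a flat line bundle with holonomy $e^{\pm ij\alpha_p}\ne1$ along this loop. That bundle has no nonzero parallel section over $S'$. By Rellich's compactness theorem,
$$\|u_j\|_{L^2(S')}\le C_{j,U}\|\nabla u_j\|_2.$$

Fix a real trigonometric polynomial $g=\sum g_je^{ij\theta}$ with $g_0=1$ and $g\le0$ outside $I$. For example, take twice a Fejér kernel of high degree centred in $I$, minus one. Since $u\ge0$ and $u$ vanishes on $B\times I$, we have $\int ug\,d\theta\le0$ on $B$. Hence $0\le u_0\le\sum_{j\ne0}|g_j||u_j|$ on $B$. The sum is finite, so $\|u_0\|_{L^2(B)}^2\le C_U\mathcal E$.

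*Step 3: the supremum.* The function $u_0$ extends to a $\Lambda$-Lipschitz function on $S$, and $S$ is bi-Lipschitz equivalent to a smooth closed surface. The Poincaré and Sobolev inequalities give $\|u_0\|_{L^m}\le C_{m,U}\mathcal E^{1/2}$.

Let $h=\sup u_0$. Then $u_0\ge h/2$ on a ball of radius $h/(2\Lambda)$, whose area is at least $c(h/\Lambda)^2$. Therefore $h\,(h/\Lambda)^{2/m}\le C_{m,U}\mathcal E^{1/2}$. ∎
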